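\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HS}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Affine isoperimetric inequalities and the Hele-Shaw flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ivaki found that the Busemann-Petty centroid ratio of a planar origin-symmetric convex body decreases along a centro-affine curvature flow, and he proposed to carry this approach to higher dimensions. We show that in high dimensions no centro-affine curvature flow has this property, and that the Hele-Shaw flow has it in every dimension. Along this one flow, the ratios in the $L_q$ Busemann-Petty centroid, $L_q$ Petty projection, Blaschke-Santal\'o, Lutwak-Zhang, affine isoperimetric and random simplex inequalities are all monotone, and every convex body converges in $\mathcal{C}^\infty$ to a ball. The flow also has a $GL(n)$-equivariant version. The main tool is a maximum principle for the torsion function of a centroid body.
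\end{abstract}

\maketitle

\section{Introduction}
We work in $\R^n$, $n\geq2$, with unit ball $B$ and volume $V$. Let $\K^n$ be the set of convex bodies, and let $\K^n_0$ consist of those with the origin as an interior point. Let $\F^n$ be the set of convex bodies whose boundary is $\mathcal{C}^\infty$ and contains no segment, and let $\F^n_+$ consist of those with positive Gauss curvature. The support function of $K$ is $h_K$. For $K\in\F^n$, the boundary point with outer normal $u$ is $\nabla h_K(u)$.

For $1\leq q<\infty$, the $L_q$ centroid body and the $L_q$ projection body of $K\in\K^n_0$ are given, up to constant factors that play no role here, by
\[
h_{\Gamma_qK}^q(u)=\frac1{V(K)}\int_K|\langle x,u\rangle|^qdx,\qquad
h_{\Pi_qK}^q(x)=\int_{\Sp}|\langle x,u\rangle|^qh_K^{1-q}dS_K(u),
\]
where $S_K$ is the surface area measure. Put $\Gamma=\Gamma_1$. The Busemann-Petty centroid inequality \cite{Pe} says that origin-centered ellipsoids minimize $V(\Gamma K)/V(K)$. Among bodies of given volume, they also maximize the volume of the polar projection body $\Pi_1^\ast K$ (Petty), the volume of the polar body $K^s$ with respect to the Santal\'o point (Blaschke, Santal\'o), and the affine surface area $\Omega(K)$. They minimize the mean volume $\Sigma(K)$ of a simplex with independent uniform vertices in $K$ (Blaschke, Groemer). See \cite[Chapter 10]{Sc} for these results and \cite{CG,LYZ,LZ} for the $L_q$ versions.

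A monotonicity formula strengthens such an inequality: it compares a body with every stage of an evolution that ends at an ellipsoid. Andrews \cite{An} showed that the affine isoperimetric ratio is monotone along the affine normal flow. That flow belongs to the family
\begin{equation}\label{e: centro}
\partial_th=-h\,\phi(\kappa),\qquad \kappa=\frac1{h^{n+1}\mathcal{S}},
\end{equation}
where $\mathcal{S}$ is the reciprocal Gauss curvature and $\phi$ is smooth with $\phi'>0$. These are the parabolic second-order flows that commute with $SL(n)$. Stancu \cite{St} introduced the cases $\phi(\kappa)=\kappa^{p/(p+n)}$ and proved that they increase $V(K)V(K^\ast)$. Nakamura and Tsuji \cite{NT} proved that the volume product of even functions is monotone along the heat flow.

For the centroid ratio, the only formula of this kind that we know is planar. Ivaki \cite{Iv1} proved that $V(\Gamma K)/V(K)$ decreases along (\ref{e: centro}) when $n=2$, $K=-K$ and $\phi(\kappa)=\kappa$. His argument uses the fact that $\Pi_1$ acts on such bodies as a rotation and a dilation. He closed by proposing to study this flow in $\R^n$ through the evolution of $\Gamma K$ and related bodies. Its convergence was later obtained by other means \cite{Iv2}.

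We shall see that the planar formula does not extend, and that a different flow does what was hoped for. Let $p_K$ be the torsion function of $K$, that is, $\Delta p_K=-1$ in $K$ and $p_K=0$ on $\partial K$. For $K\in\F^n$ put
\[
v_K(u)=|\nabla p_K|(\nabla h_K(u)).
\]
We consider the volume-preserving evolution
\begin{equation}\label{e: flow}
\partial_th_{K_t}=v_{K_t}-\frac1nh_{K_t},\qquad K_0=K.
\end{equation}
Up to dilation, this is the Hele-Shaw flow of a drop of viscous fluid squeezed between two plates; see \cite{STW}. We use its standard weak formulation as an obstacle problem, which makes sense for every convex body.

\begin{thmA}
Let $n\geq2$ and $K\in\K^n_0$, and let $\{K_t\}_{t\geq0}\subset\K_0^n$ be the solution of (\ref{e: flow}).
\begin{enumerate}
\item For every $q\geq1$, the quantities
\[
V(\Gamma_qK_t),\qquad \Sigma(K_t)
\]
are non-increasing in $t$, and the quantities
\[
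V(\Pi_q^\ast K_t),\qquad V(K_t^s),\qquad V((\Gamma_qK_t)^\ast),\qquad \Omega(K_t)
\]
are non-decreasing in $t$.
\item If $K\in\F^n$ is not an origin-centered ellipsoid, then $V(\Gamma K_t)<V(\Gamma K)$ for all $t>0$.
\item The bodies $K_t$ are smooth for large $t$, and for all $t$ if $K\in\F^n$. They converge exponentially fast in $\mathcal{C}^\infty$ to the origin-centered ball of volume $V(K)$.
\end{enumerate}
\end{thmA}

Letting $t\to\infty$ recovers all the inequalities listed above. These inequalities are classical; the new assertion is the monotonicity. Although (\ref{e: flow}) uses a Euclidean structure, it becomes $GL(n)$-equivariant if this structure is taken from the Legendre ellipsoid of the moving body (Corollary \ref{cor: equivariant}).

Behind Theorem A are an inclusion and a sharp inequality for the torsion function. Below, $M_\delta$ is the Ulam floating body operator, which is recalled in Section \ref{sec: background}.

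\begin{thmB}
\begin{enumerate}
\item For $K\in\K^n$, $t\geq0$, $q\geq1$ and $0<\delta<1$,
\[
\Gamma_q(K_t)\subseteq(\Gamma_qK)_t,\qquad M_\delta(K_t)\subseteq(M_\delta K)_t.
\]
\item If $K\in\F^n$ has its Santal\'o point at the origin, then
\[
\int_{\Sp}\frac{v_K}{h_K^{n+1}}\,du\leq V(K^\ast).
\]
\end{enumerate}
\end{thmB}

Thus the flow interacts with centroid bodies in the way that Steiner symmetrization does (compare \cite{CG}), although no symmetrization enters the proof. The idea is to add a variable. The vector fields $z\,\partial_i+\frac12(\partial_ip_K)\,\partial_z$ preserve the set $\{(x,z):z^2\leq p_K(x)\}$, together with a measure on it that projects to the uniform measure on $K$. They therefore generate curves inside the centroid body of that measure. These curves obey linear relations, which suffice for a maximum principle. The same argument contains the concavity of $\sqrt{p_K}$, due to Makar-Limanov \cite{ML} and Kennington \cite{Ke}, and Borell's Brunn-Minkowski inequality for torsion functions \cite{Bo}.

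The last theorem explains why we pass to a nonlocal flow. Call (\ref{e: centro}) \emph{centroid monotone} in $\R^n$ if $V(\Gamma K)/V(K)$ is non-increasing along all its origin-symmetric solutions in $\F^n_+$.

\begin{thmC}
\begin{enumerate}
\item If (\ref{e: centro}) is centroid monotone in $\R^n$, $n\geq2$, then $\phi$ is affine. So, up to dilations and a change of time, the flow of \cite{Iv1} is the only candidate.
\item There is $n_0$ such that for $n\geq n_0$ no flow (\ref{e: centro}) is centroid monotone in $\R^n$.
\end{enumerate}
\end{thmC}

Section \ref{sec: background} collects the facts that we need from convex geometry. Sections \ref{sec: basic} and \ref{sec: long} treat the basic properties and the convergence of (\ref{e: flow}) by standard methods. The two parts of Theorem B are proved in Sections \ref{sec: centroid} and \ref{sec: polar}, and the proof of Theorem A is completed in the latter. Section \ref{sec: obstruction} contains the proof of Theorem C.

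\section{Background and notation}\label{sec: background}
Let $\mu$ be a compactly supported probability measure on a Euclidean space, let $1/q+1/q'=1$ and $0<\delta<1$. Define the compact convex sets
\begin{equation}\label{e: bodies}
\begin{aligned}
\Gamma_q\mu&=\Big\{\int y\,\beta(y)\,d\mu:\ \|\beta\|_{L^{q'}(\mu)}\leq1\Big\},\\
M_\delta\mu&=\Big\{\int y\,\beta(y)\,d\mu:\ 0\leq\beta\leq\frac1\delta,\ \int\beta\,d\mu=1\Big\}.
\end{aligned}
\end{equation}
Their support functions are given by
\begin{equation}\label{e: supports}
h^q_{\Gamma_q\mu}(\xi)=\int|\langle y,\xi\rangle|^qd\mu,\qquad
h_{M_\delta\mu}(\xi)=\min_{a\in\R}\Big\{a+\frac1\delta\int(\langle y,\xi\rangle-a)_+d\mu\Big\}.
\end{equation}
For the uniform measure on $K$ we obtain $\Gamma_qK$ and the Ulam floating body $M_\delta K$. Both are convex bodies and depend continuously on $K$. Huang, Slomka and Werner \cite{HSW} proved that, for a constant $c_n>0$ and every $K\in\K^n$,
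\begin{equation}\label{e: asa}
\Omega(K)=c_n\lim_{\delta\to0}\frac{V(K)-V(M_\delta K)}{(\delta V(K))^{2/(n+1)}}.
\end{equation}
If $X$ is uniform in $K$, the zonoid $\{\E[\beta(X)(X,1)]:0\leq\beta\leq1\}\subset\R^{n+1}$ has volume $\Sigma(K)/(n+1)$, by the determinant formula for zonoids \cite[Section 5.3]{Sc}. Its section at height $\delta$ is $\delta M_\delta K$. Hence
\begin{equation}\label{e: simplex}
\Sigma(K)=(n+1)\int_0^1\delta^nV(M_\delta K)\,d\delta.
\end{equation}

For $K,M\in\K^n_0$, the body $K+_qM$ has support function $(h_K^q+h_M^q)^{1/q}$, and Lutwak's $L_q$ mixed volume \cite[Section 9.1]{Sc} is
\[
V_q(K,M)=\frac qn\lim_{\varepsilon\to0^+}\frac{V(K+_q\varepsilon^{1/q}M)-V(K)}{\varepsilon}=\frac1n\int_{\Sp}h_M^qh_K^{1-q}dS_K.
\]
If $V(L)=1$, then $V_q(K,\Gamma_qL)=\frac1n\int_Lh_{\Pi_qK}^q$. This is smallest when $L$ is a sublevel set of the integrand. We get the familiar duality (see \cite{LYZ})
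\begin{equation}\label{e: duality}
\min\{V_q(K,\Gamma_qL):L\in\K^n,\ V(L)=1\}=\frac1{n+q}V(\Pi_q^\ast K)^{-q/n}.
\end{equation}

Let $L\in\F^m_+$ contain the origin in its interior. For $Y\in\partial L$ with unit normal $\nu$, let $Y^\ast=\nu/\langle Y,\nu\rangle\in\partial L^\ast$. The centro-affine metric of $\partial L$ is $\mathsf{g}=\langle dY,dY^\ast\rangle$, and the cone measure $dV_L$ is $\langle Y,\nu\rangle$ times surface measure. The infinitesimal form of the Brunn-Minkowski inequality, which goes back to Hilbert (see \cite{Mi}), states that for smooth $\eta$,
\begin{equation}\label{e: poincare}
\int_{\partial L}\eta\,dV_L=0\quad\Longrightarrow\quad(m-1)\int_{\partial L}\eta^2dV_L\leq\int_{\partial L}|d\eta|_{\mathsf{g}}^2\,dV_L.
\end{equation}

Finally, if $K\in\F^n$, then $p_K$ is smooth up to the boundary, and $v_K$ is continuous and positive. If $K\in\F^n_+$, the Hessian of $\sqrt{p_K}$ is negative definite in $\inte K$, by \cite{Ke} and the constant rank theorem of Korevaar and Lewis \cite{KL}.

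\section{Basic properties of the flow}\label{sec: basic}
Let $K\in\K^n$ and $t>0$. There is a unique compactly supported function $w\geq0$, belonging to $W^{2,r}(\R^n)$ for all $r<\infty$, such that
\begin{equation}\label{e: obstacle}
e^t\one_K+\Delta w\leq1,\quad\mbox{with equality on }\{w>0\}.
\end{equation}
The left-hand side is called the partial balayage of $e^t\one_K$; see \cite{GS}. The maximum principle gives two comparison statements for a continuous, compactly supported $\tilde w\geq0$:
\begin{itemize}
\item if $e^t\one_K+\Delta\tilde w\leq1$ as distributions on $\R^n$, then $w\leq\tilde w$;
\item if $e^t\one_K+\Delta\tilde w\geq1$ as distributions on $\{\tilde w>0\}$, then $w\geq\tilde w$.
\end{itemize}
Put $\HS_tK=\operatorname{supp}w$ and $\HS_0K=K$. By the solution of (\ref{e: flow}) we mean
\[
K_t=e^{-t/n}\HS_tK.
\]
Lemma \ref{lem: speed} below justifies this name.

\begin{proposition}\label{prop: basic}
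The maps $\HS_t$ form a semigroup on $\K^n$. They preserve inclusion, commute with similarities, and are continuous in $t$ and in $K$. For every harmonic function $\psi$ on $\R^n$,
\begin{equation}\label{e: moments}
\int_{\HS_tK}\psi\,dx=e^t\int_K\psi\,dx.
\end{equation}
If $K\subset\inte\HS_tK$, then $\HS_tK\in\F^n$. This holds for all $t>0$ when $\partial K$ is $\mathcal{C}^2$.
\end{proposition}
\begin{proof}
Almost everywhere on $\{w=0\}$ we have $\Delta w=0$, and hence $\one_K=0$. So $K\subseteq\HS_tK$ and $e^t\one_K+\Delta w=\one_{\{w>0\}}$.

Convexity follows from two results on the equation $\partial_s\varrho=\Delta\varrho^m$, $m>1$. By \cite{DHL}, concavity of $\varrho^{(m-1)/2}$ on its support is preserved if $\varrho^{m-1}$ is initially smooth up to the boundary of the support, with non-zero gradient there. Such data approximate $e^t\one_K$ in $L^1$, and the equation is an $L^1$ contraction. So the solution $\varrho_m$ starting from $e^t\one_K$ is log-concave at each time. By \cite{BBH}, $\varrho_m(\cdot,1)$ converges in $L^1$ to the partial balayage of the initial datum as $m\to\infty$. Thus $\{w>0\}$ agrees almost everywhere with a convex set. As it is open, $\HS_tK$ is convex, and
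\[
\Delta w=\one_{\HS_tK}-e^t\one_K.
\]
This gives (\ref{e: moments}). If $w'$ solves (\ref{e: obstacle}) for the body $\HS_tK$ and the time $\tau$, then $e^\tau w+w'$ solves it for $K$ and $t+\tau$. This is the semigroup property. Preservation of inclusion follows by comparison, and equivariance by uniqueness. These two properties imply continuity in $K$. Continuity in $t$ holds because the convex bodies $\HS_tK$ increase and have volume $e^tV(K)$.

If $K\subset\inte\HS_tK$, then $w$ solves the classical obstacle problem $\Delta w=\one_{\{w>0\}}$ near $\partial\HS_tK$. At each boundary point, the contact set contains a half-space bounded by a hyperplane through that point. By the theorems of Caffarelli \cite{Ca} and Kinderlehrer-Nirenberg \cite{KN}, the boundary is real analytic. Being compact, it contains no segment. Finally, a body with $\mathcal{C}^2$ boundary is a union of balls, and $\HS_t$ dilates a ball by $e^{t/n}$ about its center.
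\end{proof}

\begin{lemma}\label{lem: speed}
Let $K\in\F^n$. As $\tau\to0^+$, the boundary of $\HS_\tau K$ is the normal graph over $\partial K$ of $\tau|\nabla p_K|+o(\tau)$. In particular, uniformly on $\Sp$,
\[
h_{\HS_\tau K}=h_K+\tau v_K+o(\tau).
\]
\end{lemma}
\begin{proof}
Let $d$ be the distance from $K$. Extend $b=|\nabla p_K|$ from $\partial K$ to the exterior so that it is constant along normals, and let $\psi$ be harmonic in $K$ with boundary values $b^2$. For fixed $\gamma>0$, $\gamma\neq1$, define the continuous function
\[
\tilde w=\gamma\tau p_K+\tfrac12\gamma^5\tau^2\psi\ \mbox{ in }K,\qquad
\tilde w=\tfrac1{2\gamma}(\gamma^3\tau b-d)_+^2\ \mbox{ outside }K.
\]
Then $e^\tau\one_K+\Delta\tilde w$ equals $1+(1-\gamma)\tau+O(\tau^2)$ in $\inte K$, and $\gamma^{-1}+O(\tau)$ in $\{0<d<\gamma^3\tau b\}$. Its singular part lies on $\partial K$ and has density $\gamma(1-\gamma)\tau b+O(\tau^2)$. So for small $\tau$, comparison gives $w\leq\tilde w$ if $\gamma>1$ and $w\geq\tilde w$ if $\gamma<1$. Since $\gamma$ can be taken arbitrarily close to $1$, the first claim follows. By strict convexity, the support points of $\HS_\tau K$ converge uniformly to those of $K$, which gives the second claim.
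\end{proof}

The speed can also be read off from the set
\[
\widehat K=\{(x,z)\in K\times\R:\ z^2\leq p_K(x)\}.
\]

\begin{lemma}\label{lem: lift}
If $K\in\F^n$, then $h_{\widehat K}(u,2\sqrt\tau)=h_K(u)+\tau v_K(u)+o(\tau)$, uniformly for $u\in\Sp$.
\end{lemma}
\begin{proof}
The left-hand side is the maximum of $\langle x,u\rangle+2\sqrt{\tau p_K(x)}$ over $K$. The choice $x=\nabla h_K(u)-\tau v_K(u)u$ gives the lower bound. A maximizer $x$ tends uniformly to $\nabla h_K(u)$, and its distance from $\partial K$ is at most $s=h_K(u)-\langle x,u\rangle$. Hence $p_K(x)\leq(v_K(u)+o(1))s$. The upper bound now follows from $2\sqrt{\tau vs}-s\leq\tau v$.
\end{proof}

\section{Long time behavior}\label{sec: long}
We combine the evolution of the second moment with the Saint-Venant inequality, as Craig, Kim and Yao \cite{CKY} did for a related problem.

\begin{proposition}\label{prop: convergence}
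Let $K\in\K^n$ and $V(K)=V(B)$. Then
\begin{equation}\label{e: rate}
\int_{K_t\triangle B}\big||x|^2-1\big|\,dx\leq e^{-2t/n}\int_{K\triangle B}\big||x|^2-1\big|\,dx.
\end{equation}
Moreover, $K_t\in\F^n$ for large $t$, and $K_t\to B$ exponentially fast in every $\mathcal{C}^k$.
\end{proposition}
\begin{proof}
Put $I(K)=\int_K|x|^2$. The left-hand side of (\ref{e: rate}) is $I(K_t)-I(B)$. By continuity, it is enough to prove (\ref{e: rate}) for $K\in\F^n$. Lemma \ref{lem: speed} and Green's formula give the right derivative
\[
\frac{d^+}{dt}I(K_t)=2n\int_{K_t}p_{K_t}-\frac2nI(K_t).
\]
The Saint-Venant inequality says that $\int p_{K_t}\leq\int p_B=I(B)/n^2$, and (\ref{e: rate}) follows.

Consequently $V(K_t\triangle B)=O(e^{-t/n})$, and by convexity $K_t\to B$ in the Hausdorff metric. Meanwhile $e^{-t/n}K$ shrinks to the origin. So for large $t$ the rescaled function $w$ solves the classical obstacle problem in the ball of radius $1/2$ about any point of $\partial K_t$, and it vanishes on half of that ball. The estimates of \cite{Ca,KN} (see also \cite{PSU}) then bound the radial function of $K_t$ in every $\mathcal{C}^k$, independently of $t$. Interpolation with the decay in $L^1$ finishes the proof.
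\end{proof}

\section{A maximum principle for centroid bodies}\label{sec: centroid}
Call a compact set $C\subset\R^n\times\R$ \emph{mobile} if for each $(x,z)\in C$ there are $\mathcal{C}^2$ curves $s\mapsto(x_i(s),z_i(s))\in C$, $i=1,\dots,n$, defined near $s=0$ and equal to $(x,z)$ at $s=0$, such that
\begin{equation}\label{e: mobile}
\dot x_i(s)=z_i(s)e_i,\qquad\sum_{i=1}^n\ddot z_i(0)=-\frac z2.
\end{equation}
These conditions are linear, so a Minkowski sum of mobile sets is mobile.

\begin{lemma}\label{lem: max}
Let $C$ be mobile.
\begin{enumerate}
\item If $\psi$ is $\mathcal{C}^2$ and $z^2-\psi(x)$ has a local maximum on $C$ at a point $(x,z)$ with $z\neq0$, then $\Delta\psi(x)\geq-1$.
\item If the projection of $C$ to $\R^n$ lies in $M\in\F^n$, then $C\subseteq\widehat M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Along the $i$th curve,
\[
\frac d{ds}\big(z_i^2-\psi(x_i)\big)=z_i\big(2\dot z_i-\partial_i\psi(x_i)\big).
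\]
The last factor must vanish at $s=0$. Hence the second derivative at $s=0$ is $z(2\ddot z_i-z\,\partial_{ii}\psi)$, and it is non-positive. Summing over $i$ gives $-z^2(1+\Delta\psi)\leq0$.

For the second claim, we may dilate $M$ slightly about an interior point and assume that the projection lies in $\inte M$. Let $\lambda=\max_Cz^2/p_M(x)$. If $\lambda>0$, the first claim applies to $\psi=\lambda p_M$ and gives $\lambda\leq1$.
\end{proof}

Let $K\in\F^n$ and $p=p_K$. Let $X$ be uniform in $K$, let $\vartheta$ be an independent uniform angle, and put $N=\sqrt{p(X)}\cos\vartheta$. The law of $(X,N)$ is the measure
\[
d\mu_K=\frac{dx\,dz}{\pi V(K)\sqrt{p(x)-z^2}}\qquad\mbox{on }\widehat K.
\]
In the rest of this section, $Z$ stands for $\Gamma_q$ or $M_\delta$. By (\ref{e: supports}), the projection of $Z\mu_K$ to $\R^n$ is $ZK$.

\begin{lemma}\label{lem: mobile}
If $K\in\F^n$, then $\widehat K$ and $Z\mu_K$ are mobile.
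\end{lemma}
\begin{proof}
The smooth vector field $z\,\partial_i+\frac12(\partial_ip)\,\partial_z$ is divergence free and annihilates $p(x)-z^2$. So its flow $T^i_s$ preserves $\widehat K$ and $\mu_K$. Along its trajectories, $\dot x=ze_i$ and $\ddot z=\frac12z\,\partial_{ii}p$. As $\Delta p=-1$, the trajectories satisfy (\ref{e: mobile}), and $\widehat K$ is mobile.

Now let $\int y\beta(y)\,d\mu_K$ be a point of $Z\mu_K$, as in (\ref{e: bodies}). The curves
\[
s\mapsto\int T^i_s(y)\,\beta(y)\,d\mu_K(y)=\int y\,\beta(T^i_{-s}y)\,d\mu_K(y)
\]
satisfy (\ref{e: mobile}) by linearity. They lie in $Z\mu_K$, because $\beta\circ T^i_{-s}$ has the same distribution as $\beta$.
\end{proof}

The next lemma shows that $Z\mu_K$ encodes the speed of $Z\HS_tK$ just as $\widehat K$ encodes that of $\HS_tK$.

\begin{lemma}\label{lem: speedZ}
If $K\in\F^n$, then $h_{Z\HS_\tau K}(u)=h_{Z\mu_K}(u,2\sqrt\tau)+o(\tau)$, uniformly for $u\in\Sp$.
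\end{lemma}
\begin{proof}
Let $X_\tau$ be uniform in $\HS_\tau K$, and put $U=\langle X,u\rangle$ and
\[
P(a)=\frac1{V(K)}\int_{K\cap\{\langle x,u\rangle=a\}}p.
\]
For $\psi(x)=(\langle x,u\rangle-a)_+$, Green's formula gives
\[
\int_{\partial K}\psi|\nabla p|-\int_K\psi=-\int_K\langle\nabla\psi,\nabla p\rangle=V(K)P(a).
\]
So by Lemma \ref{lem: speed},
\[
\E(\langle X_\tau,u\rangle-a)_+-\E(U-a)_+=\tau P(a)+o(\tau).
\]
On the other hand, $N$ is symmetric given $X$, whence
\[
\E(U+2\sqrt\tau N-a)_+-\E(U-a)_+=\tfrac12\E\big(2\sqrt\tau|N|-|U-a|\big)_+=\tau P(a)+o(\tau).
\]
For the last step, integrate first along lines parallel to $u$. Use $\int_\R(c-|s|)_+ds=c^2$, $\E\cos^2\vartheta=\frac12$, and the uniform continuity of $p$ extended by zero. Both errors are uniform in $u$ and in $a\in[-R,R]$, where we fix $R$ so that all the variables take values in $(-R,R)$ for small $\tau$.

By (\ref{e: supports}), this proves the claim for $M_\delta$. On $[-R,R]$, the function $|s|^q$ is a constant plus an integral of the functions $(s-a)_+$ against a finite signed measure. So the $q$th moments of $\langle X_\tau,u\rangle$ and $U+2\sqrt\tau N$ differ by $o(\tau)$. They are bounded away from zero, and the claim for $\Gamma_q$ follows.
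\end{proof}

\subsection{Proof of Theorem B(1)}
Let $K,M\in\F^n$ satisfy $ZK\subseteq M$, and fix $\gamma>1$. By Lemmas \ref{lem: max} and \ref{lem: mobile}, $Z\mu_K\subseteq\widehat M$. Lemmas \ref{lem: speedZ} and \ref{lem: lift} now yield
\[
h_{Z\HS_\tau K}\leq h_M+\tau v_M+o(\tau).
\]
Since $v_M>0$, Lemma \ref{lem: speed} shows that $Z\HS_\tau K\subseteq\HS_{\gamma\tau}M$ for all small $\tau$.

The set of $t\geq0$ with $Z\HS_tK\subseteq\HS_{\gamma t}M$ is closed and contains $0$. If it contains $t$, we may apply the preceding argument to $\HS_tK,\HS_{\gamma t}M\in\F^n$ and see that it contains a right neighborhood of $t$. So it is $[0,\infty)$. Let $\gamma\to1$ and $M\to ZK$, and then approximate an arbitrary $K\in\K^n$ by bodies in $\F^n$. We obtain $Z\HS_tK\subseteq\HS_tZK$. Multiplying by $e^{-t/n}$ gives the claim.\qed

The same reasoning applies to sums. If $K,L,M\in\F^n$ and $K+L\subseteq M$, then $\widehat K+\widehat L\subseteq\widehat M$ by Lemma \ref{lem: max}; this is Borell's theorem \cite{Bo}. Hence $h_{\HS_\tau K}+h_{\HS_\tau L}\leq h_M+\tau v_M+o(\tau)$. Repeating the argument above, we find
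\begin{equation}\label{e: sum}
K_t+L_t\subseteq(K+L)_t\qquad\mbox{for all }K,L\in\K^n.
\end{equation}

\subsection{Strict monotonicity}
\begin{proposition}\label{prop: strict}
Let $K\in\F^n\cap\K^n_0$. If $V(\Gamma K_t)=V(\Gamma K)$ for some $t>0$, then $K$ is an origin-centered ellipsoid.
\end{proposition}
\begin{proof}
By Theorem B(1) and the semigroup property, $V(\Gamma K_r)$ is non-increasing in $r$. So it is constant on $[0,t]$, and $\Gamma\HS_rK=\HS_r\Gamma K$ there. Fix $r\in(0,t)$ and put $L=\HS_rK$ and $M=\Gamma L$. Since $\Gamma K$ has a $\mathcal{C}^2$ boundary \cite{Pe}, we have $M\in\F^n$. Also $\Gamma\HS_\tau L=\HS_\tau M$ for small $\tau$.

Write $\Gamma\mu_L=\{(x,z):x\in M,\ |z|\leq g(x)\}$, where $g$ is concave, even, and positive in $\inte M$. By Lemma \ref{lem: max}, $p_M-g^2$ is non-negative. It is superharmonic in the viscosity sense, and hence in the usual sense. If it is not identically zero, Hopf's lemma gives $g^2\leq(1-c)p_M$ for some $c>0$. Then $h_{\Gamma\HS_\tau L}\leq h_M+(1-c)\tau v_M+o(\tau)$ by Lemmas \ref{lem: speedZ} and \ref{lem: lift}, which contradicts Lemma \ref{lem: speed}. Thus $g^2=p_M$.

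Let $(X,N)$ have law $\mu_L$. Put $f=\sqrt{p_L}$, $m=\E f(X)$ and $A=\E[X\otimes X/f(X)]$; note that $1/f$ is integrable. Given $X$, the variable $|N|$ has density $2/(\pi f(X))$ at $0$, and $|N|\leq s$ has probability at most $s/f(X)$. By dominated convergence,
\[
h_{\Gamma\mu_L}(\theta,1)=\E|N|+\E(|\langle X,\theta\rangle|-|N|)_+=\frac2\pi m+\frac1\pi\langle A\theta,\theta\rangle+o(|\theta|^2).
\]
The left-hand side is $\max_x\{\langle x,\theta\rangle+g(x)\}$. Hence $g(0)=2m/\pi$ and $-D^2g(0)=\frac\pi2A^{-1}$, so that
\[
1=-\Delta g^2(0)=2m\tr A^{-1}.
\]
Integration by parts gives $\E[X\otimes\nabla f]=-m\operatorname{Id}$ and $\E[f|\nabla f|^2]=\frac12\E\langle\nabla f,\nabla p_L\rangle=\frac m2$. Therefore
\[
\E\Big[\frac1f\big|f\nabla f+mA^{-1}X\big|^2\Big]=\frac m2-m^2\tr A^{-1}=0.
\]
So $\nabla p_L$ is linear, and $L$ is an origin-centered ellipsoid. Let $r\to0$.
\end{proof}

\section{Polar bodies and monotonicity}\label{sec: polar}
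\subsection{Proof of Theorem B(2)}
By smooth approximation and the Schauder estimates, we may assume that $K\in\F^n_+$. Put $p=p_K$ and $f=\sqrt p$, and let subscripts on these functions denote partial derivatives. This time we add two variables:
\[
C=\{(x,z)\in K\times\R^2:\ |z|^2\leq p(x)\}.
\]
The boundary of $C$ is smooth. It has positive curvature where $z\neq0$ because $D^2f<0$, and where $z=0$ because $K\in\F^n_+$. So $L=C^\ast\in\F_+^{n+2}$.

For $x\in\inte K$ and $\zeta\in\mathbb{S}^1$, the point $(x,f\zeta)\in\partial C$ corresponds to $(y,\ell\zeta)\in\partial L$, where
\[
\ell=\frac1{f-\langle x,\nabla f\rangle},\qquad y=-\ell\,\nabla f.
\]
The map $x\mapsto y$ is a diffeomorphism onto $\inte K^\ast$. By duality, $\ell-\langle y,\nabla_y\ell\rangle=1/f$. The cone measure and the centro-affine metric of $\partial L$ are thus
\[
dV_L=\frac\ell f\,dy\,d\zeta,\qquad\mathsf{g}=-\ell\,D^2f(dx,dx)+f\ell\,d\zeta^2.
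\]

We apply (\ref{e: poincare}) to the functions $\eta^i=\frac12p_i=ff_i$, which are smooth on all of $\partial L$. The centroid of $K^\ast$ is the origin, so $\int\eta^idV_L=-2\pi\int_{K^\ast}y_i\,dy=0$. Put $Q=-\langle(D^2f)^{-1}\nabla f,\nabla f\rangle$. From $\nabla\eta^i=f_i\nabla f+fD^2f\,e_i$ we obtain
\[
\ell\,|d\eta^i|^2_{\mathsf{g}}=f_i^2Q-2ff_i^2-f^2f_{ii}.
\]
Sum over $i$ and use $-f\Delta f-|\nabla f|^2=\frac12$. Then (\ref{e: poincare}) yields
\begin{equation}\label{e: afterP}
0\leq\int_{K^\ast}\Big(\frac12-|\nabla f|^2\Big[1+(n+1)f\ell-\frac Qf\Big]\Big)dy,
\end{equation}
and the integral converges absolutely.

The subtracted term is a divergence. Indeed, let $\mathcal{D}=\langle y,\nabla_y\rangle$. Then $\mathcal{D}\ell=\ell-1/f$, and so $\mathcal{D}(\nabla f)=\mathcal{D}(-y/\ell)=\nabla f/(f\ell)$. By the chain rule, $\mathcal{D}f=-Q/(f\ell)$. Hence
\[
\operatorname{div}_y\Big(|y|^2\frac f\ell\,y\Big)=|y|^2\Big[(n+2)\frac f\ell+\frac{\mathcal{D}f}{\ell}-\frac{f\,\mathcal{D}\ell}{\ell^2}\Big]=|\nabla f|^2\Big[1+(n+1)f\ell-\frac Qf\Big].
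\]
As $y\to u/h_K(u)\in\partial K^\ast$, we have $x\to\nabla h_K(u)$ and
\[
\frac f\ell=p-\tfrac12\langle x,\nabla p\rangle\to\tfrac12h_K(u)v_K(u).
\]
Apply the divergence theorem on $rK^\ast$ and let $r\to1$. Inequality (\ref{e: afterP}) becomes
\[
0\leq\frac12V(K^\ast)-\frac12\int_{\Sp}v_Kh_K^{-n-1}du,
\]
as claimed.\qed

\subsection{Proof of Theorem A}
Part (2) is Proposition \ref{prop: strict}, and part (3) is contained in Propositions \ref{prop: basic} and \ref{prop: convergence}. For part (1), the semigroup property allows us to compare only the times $0$ and $t$.

The flow preserves volume, so Theorem B(1) gives $V(\Gamma_qK_t)\leq V(\Gamma_qK)$ and $V(M_\delta K_t)\leq V(M_\delta K)$. By (\ref{e: simplex}) and (\ref{e: asa}), the latter implies $\Sigma(K_t)\leq\Sigma(K)$ and $\Omega(K_t)\geq\Omega(K)$.

Next we treat projection bodies. For $q>1$, the body $K+_qM$ is the closed convex hull of the bodies $aK+bM$ with $a,b>0$ and $a^{q'}+b^{q'}=1$. Since the flow preserves inclusion and commutes with dilations, (\ref{e: sum}) gives $K_t+_qM_t\subseteq(K+_qM)_t$ for all $q\geq1$. Replacing $M$ by $\varepsilon^{1/q}M$ and letting $\varepsilon\to0$, we get $V_q(K_t,M_t)\leq V_q(K,M)$. So for every $L$ of volume $1$,
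\[
V_q(K_t,\Gamma_q(L_t))\leq V_q(K_t,(\Gamma_qL)_t)\leq V_q(K,\Gamma_qL).
\]
By (\ref{e: duality}), $V(\Pi_q^\ast K_t)\geq V(\Pi_q^\ast K)$.

For the volume product, we may assume by continuity and translation that $K\in\F^n$ has its Santal\'o point at the origin. The Santal\'o point $s_\tau$ of $\HS_\tau K$ tends to $0$ with $\tau$. By Lemma \ref{lem: speed}, the minimizing property of the Santal\'o point, and Theorem B(2),
\begin{align*}
e^{-\tau}V(K_\tau^s)&=\frac1n\int_{\Sp}\big(h_K+\tau v_K-\langle s_\tau,u\rangle\big)^{-n}du+o(\tau)\\
&=V((K-s_\tau)^\ast)-\tau\int_{\Sp}v_Kh_K^{-n-1}du+o(\tau)\geq(1-\tau)V(K^s)+o(\tau).
\end{align*}
The same computation applies at each time. So the continuous function $V(K_t^s)$ has non-negative lower right derivative everywhere, and it is non-decreasing. Applying this to the origin-symmetric body $\Gamma_qK$ and using Theorem B(1), we finally obtain
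\[
V((\Gamma_qK_t)^\ast)\geq V(((\Gamma_qK)_t)^\ast)\geq V((\Gamma_qK)^\ast).\qed
\]

Call $K$ isotropic if $\int_Kx\otimes x\,dx$ is a multiple of the identity, that is, if its Legendre ellipsoid is a ball.

\begin{corollary}\label{cor: equivariant}
For $K\in\K^n_0$, choose $\Phi\in SL(n)$ such that $\Phi K$ is isotropic, and put $\mathcal{A}_tK=\Phi^{-1}(\Phi K)_t$. The maps $\mathcal{A}_t$ form a $GL(n)$-equivariant semigroup along which Theorem A(1) holds. As $t\to\infty$, $\mathcal{A}_tK$ converges in $\mathcal{C}^\infty$ to a dilate of the Legendre ellipsoid of $K$.
\end{corollary}
\begin{proof}
Two isotropic linear images of $K$ differ by a similarity, so $\mathcal{A}_t$ is well defined and equivariant. The polynomials $x_ix_j$ and $x_i^2-x_j^2$, $i\neq j$, are harmonic. By (\ref{e: moments}), $(\Phi K)_t$ stays isotropic, and the semigroup property follows. The rest is Theorem A.
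\end{proof}

\section{Centro-affine curvature flows}\label{sec: obstruction}
For $K\in\K^n$ define the norm
\begin{equation}\label{e: G}
G_K(x)=\frac1{(n+1)V(\Gamma K)}\int_{\Sp}|\langle x,\theta\rangle|\,dS_{\Gamma K}(\theta).
\end{equation}
It depends continuously on $K$. Equation (\ref{e: centro}) is strictly parabolic, so it has a short-time solution from each $K\in\F^n_+\cap\K^n_0$. Along this solution,
\[
\partial_th_{\Gamma K}(\theta)=-\frac1{V(K)}\int_{\Sp}\big(|\langle\nabla h,\theta\rangle|-h_{\Gamma K}(\theta)\big)\phi(\kappa)h\mathcal{S}\,du.
\]
Integrating against $S_{\Gamma K}$ and using $\frac d{dt}V(K)=-\int\phi(\kappa)h\mathcal{S}\,du$, we find
\[
\frac d{dt}\log\frac{V(\Gamma K)}{V(K)}=-\frac{n+1}{V(K)}J_\phi(K),\qquad J_\phi(K)=\int_{\Sp}\big(G_K(\nabla h)-1\big)\phi(\kappa)h\mathcal{S}\,du.
\]
Dilations do not change the ratio, so $J_\phi=0$ for constant $\phi$. Centroid monotonicity requires $J_\phi(K)\geq0$ for all origin-symmetric $K\in\F^n_+$.

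\subsection{Proof of Theorem C(1)}
Let $r>0$, let $Y\neq0$ be a spherical harmonic of even degree $k>0$, and let $K^\varepsilon$ have support function $h^\varepsilon=r(1+\varepsilon Y)$. Its radial function is $h^\varepsilon+O(\varepsilon^2)$. By the determinant formula for zonoids, $G_K(x)$ is proportional to $\int_{K^{n-1}}|\det(x,x_2,\dots,x_n)|$. We expand this in polar coordinates and use the Funk-Hecke theorem. The constant factor is fixed by the vanishing of $J_\phi$ for constant $\phi$. The result is
\begin{equation}\label{e: linear}
G_{K^\varepsilon}(\nabla h^\varepsilon)-1=\varepsilon\big(1+(n^2-1)\lambda_k\big)Y+O(\varepsilon^2).
\end{equation}
Here $\lambda_k$ is the $k$th multiplier of the kernel $\int|\det(u,u_2,\dots,u_n)|\,du_3\cdots du_n$, normalized by $\lambda_0=1$. This kernel is continuous, so $\lambda_k\to0$. Fix $k$ such that the coefficient in (\ref{e: linear}) is not zero.

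Now we superimpose fast oscillations. Fix $e\in\Sp$ and an even smooth function $\chi$ that vanishes near $\pm e$ and for which $\alpha=\chi\cdot(1-\langle u,e\rangle^2)$ takes values in $[0,1)$. For small $|\varepsilon|$ and large $j$,
\[
h^{\varepsilon,j}=h^\varepsilon-rj^{-2}\chi\cos(j\langle u,e\rangle)
\]
is the support function of an origin-symmetric body in $\F^n_+$. It tends to $h^\varepsilon$ in $\mathcal{C}^1$ as $j\to\infty$. Up to $O(1/j)$, the Hessian is changed by a matrix of rank at most one. Thus
\[
\mathcal{S}^{\varepsilon,j}=\mathcal{S}^\varepsilon\big(1+\alpha^\varepsilon\cos(j\langle u,e\rangle)\big)+O(1/j),
\]
where $\alpha^\varepsilon\to\alpha$ uniformly as $\varepsilon\to0$. Put
\[
\bar\phi(\kappa,a)=\frac1{2\pi}\int_0^{2\pi}(1+a\cos s)\,\phi\Big(\frac\kappa{1+a\cos s}\Big)ds.
\]
Letting $j\to\infty$ in $J_\phi\geq0$ gives
\[
\int_{\Sp}\big(G_{K^\varepsilon}(\nabla h^\varepsilon)-1\big)\bar\phi(\kappa^\varepsilon,\alpha^\varepsilon)h^\varepsilon\mathcal{S}^\varepsilon du\geq0.
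\]
Divide by $\varepsilon$ and let $\varepsilon\to0$ from both sides. With $\kappa=r^{-2n}$, we obtain $\int Y\bar\phi(\kappa,\alpha)\,du=0$. Let $\alpha$ tend almost everywhere to $a\one_{\{Y>0\}}$, keeping $0\leq\alpha\leq a<1$. As $\int Y=0$, it follows that $\bar\phi(\kappa,a)=\phi(\kappa)$. But
\[
\bar\phi(\kappa,a)=\phi(\kappa)+\tfrac14a^2\kappa^2\phi''(\kappa)+o(a^2).
\]
Since $r$ is arbitrary, $\phi''\equiv0$.\qed

\subsection{Proof of Theorem C(2)}
By the first part, we may take $\phi(\kappa)=\kappa$. Then
\[
J_\phi(K)=n\int_{K^\ast}\big(G_K(\nabla h_K(y))-1\big)dy.
\]
This expression is continuous on $\K^n_0$, since gradients of convergent convex functions converge almost everywhere. It therefore suffices to find an origin-symmetric polytope for which it is negative. Our polytope almost fills the cube $D=[-1,1]^n$, but the vertices that carry most of the volume of its polar are shorter than a typical point of $D$. All asymptotic statements below refer to $n\to\infty$.

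Put $F_0(s)=s-s^2/2$ on $[0,1]$. Choose $\eta\in\mathcal{C}_c^\infty(0,1)$ with $\int\eta>0>\int F_0\eta$, and set
\[
F_1=(1+\varepsilon\eta)F_0,\qquad F_2=\min\{s,(1+\delta)F_0\}.
\]
We have $\int F_1'^2=\frac13+2\varepsilon\int F_0\eta+O(\varepsilon^2)$ and $\int F_0/F_1=1-\varepsilon\int\eta+O(\varepsilon^2)$. So we can fix first $\varepsilon>0$ and then $\delta>0$ such that $F_1,F_2$ are concave with derivatives in $[0,1]$, and
\begin{equation}\label{e: profiles}
\int_0^1F_1'^2<\frac13,\qquad\int_0^1\frac{F_2}{F_1}<1.
\end{equation}
For $l=1,2$, define $a^l\in D$ by $a^l_1+\dots+a^l_j=nF_l(j/n)$. Let $W$ be the group of signed permutations of the coordinates, and put
\[
P_l=\operatorname{conv}(Wa^l),\qquad K=\operatorname{conv}(P_1\cup P_2)\subseteq D.
\]

\begin{lemma}\label{lem: polytope}
We have $V(K)/V(D)\to1$. The proportion of $K^\ast$ on which $\nabla h_K\in Wa^1$ tends to $1$.
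\end{lemma}
\begin{proof}
On the cone $y_1\geq\dots\geq y_n\geq y_{n+1}:=0$,
\begin{equation}\label{e: chamber}
h_{P_l}(y)=n\sum_{j=1}^n(y_j-y_{j+1})F_l(j/n).
\end{equation}
So $x\in P_2$ whenever, for each $j$, the $j$ largest of the numbers $|x_i|$ have sum at most $nF_2(j/n)$. For $x\in D$ this sum is at most $j$, and $F_2(s)=s$ near $0$. For uniformly distributed $x$ it is, by the Glivenko-Cantelli theorem, $nF_0(j/n)+o(n)$ uniformly in $j$, with probability tending to $1$. This proves the first claim.

Let $y$ have density proportional to $\exp(-h_{P_1})$ on the cone. By (\ref{e: chamber}), the variables $n(y_j-y_{j+1})F_1(j/n)$ are independent standard exponentials. The function $F_2/F_1$ is bounded and continuous. So $h_{P_2}(y)/h_{P_1}(y)\to\int F_2/F_1<1$ in probability. By homogeneity and symmetry, $h_{P_2}<h_{P_1}$ on a proportion $1-o(1)$ of $P_1^\ast$. This part of $P_1^\ast$ lies in $K^\ast=P_1^\ast\cap P_2^\ast$, and $\nabla h_K\in Wa^1$ almost everywhere on it.
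\end{proof}

We use the mean central limit theorem in the following form \cite{Go}. If $\xi_i$ are independent, symmetric and bounded by $m$, then
\begin{equation}\label{e: clt}
\E\Big|\sum\xi_i\Big|\leq\sqrt{2/\pi}\Big(\sum\E\xi_i^2\Big)^{1/2}+m.
\end{equation}

\begin{lemma}\label{lem: normals}
Let $\sigma$ be the measure $S_{\Gamma K}$ normalized to have mass $1$, and let $r=\sqrt{2/(3\pi)}$. Then $\int h_{\Gamma K}\,d\sigma\to r$ and $\int\|\theta\|_\infty\,d\sigma(\theta)\to0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem: polytope} and the Cauchy-Schwarz inequality, $h_{\Gamma K}=h_{\Gamma D}+o(1)$ uniformly on $\Sp$. By (\ref{e: clt}), $h_{\Gamma D}(\theta)\leq r+\|\theta\|_\infty$. The isoperimetric inequality and Urysohn's inequality give
\begin{equation}\label{e: upper}
\int h_{\Gamma K}\,d\sigma\leq\Big(\frac{V(\Gamma K)}{V(B)}\Big)^{1/n}\leq\frac1{nV(B)}\int_{\Sp}h_{\Gamma K}\,du\leq r+o(1).
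\end{equation}

For a lower bound we use a Gaussian comparison of the kind in \cite{LO}. Let $U$ be uniform in $[-1,1]$, and let $U'$ be an independent centered Gaussian variable of variance $1/3$. Put $H(s)=\E|sU+\sqrt{1-s^2}\,U'|$. We claim that
\[
h_{\Gamma D}(\theta)\geq H(\|\theta\|_\infty),\qquad H(s)>H(0)=r\quad\mbox{for }0<s\leq1.
\]
Indeed, $h_{\Gamma D}(\theta)=\frac12\E|\sum\theta_i\xi_i|$, where the $\xi_i$ are independent and uniform on $\mathbb{S}^2$. For $y\in\R^3$, the function $s\mapsto\E|y+\sqrt s\,\xi_1|$ equals $|y|+s/(3|y|)$ for $s<|y|^2$ and $\sqrt s+|y|^2/(3\sqrt s)$ for $s>|y|^2$. It is concave and not affine. By Jensen's inequality, the expectation strictly decreases when a vector $\xi_i$ with $\theta_i\neq0$ is replaced by a Gaussian vector with the same covariance. Do this first for all indices except one with largest $|\theta_i|$, and then for that one. This proves the claim.

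Since $H$ is continuous, the lemma follows from the claim and (\ref{e: upper}).
\end{proof}

The measure $\sigma$ is $W$-invariant. Averaging over signs, and using (\ref{e: clt}) and Jensen's inequality, we get for $a\in D$
\[
\int|\langle a,\theta\rangle|\,d\sigma\leq\sqrt{\frac2\pi}\,\frac{|a|}{\sqrt n}+\int\|\theta\|_\infty\,d\sigma.
\]
By (\ref{e: G}), $G_K(a)=\frac n{n+1}\int|\langle a,\theta\rangle|\,d\sigma\big/\int h_{\Gamma K}\,d\sigma$. Lemma \ref{lem: normals} now shows that $G_K(a)\leq\sqrt{3/n}\,|a|+o(1)$. In particular, $G_K(a^2)$ stays bounded. Since $|a^1|^2\leq n\int F_1'^2$, the first inequality in (\ref{e: profiles}) gives $\limsup G_K(a^1)<1$. The norm $G_K$ is $W$-invariant, and $\nabla h_K\in Wa^1\cup Wa^2$ almost everywhere. By Lemma \ref{lem: polytope}, $J_\phi(K)<0$ for all large $n$.\qed

\begin{remark}
We have not estimated $n_0$, and we do not know whether the flow with $\phi(\kappa)=\kappa$ is centroid monotone in $\R^3$. It also remains open whether the other affine quermassintegrals, for which ellipsoids are extremal by \cite{MY}, and the volume of the intersection body are monotone along (\ref{e: flow}).
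\end{remark}

\end{document}
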